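\documentclass[a4paper,12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=2.3cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ter}[thm]{Terminology}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\an}{\mathrm{an}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\st}{st}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\Lie}{Lie}

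\begin{document}

\title[Abelian integrals in o-minimal fields]{Abelian integrals and the failure of transfer in o-minimal fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The transfer principle for a Pfaffian chain asserts that every o-minimal field in which the defining differential equations are solved, with the right initial values, is elementarily equivalent to the real one. For the exponential function this is the Transfer Conjecture. We show that the principle is false for elliptic integrals: Euler's relation between the two lemniscatic integrals and $\pi$ fails in some o-minimal field. More generally, we determine all the semialgebraic statements about abelian integrals with algebraic data that follow from o-minimality. In particular, a polynomial identity between such integrals holds in every o-minimal field if and only if it is a consequence of the linear ones. The new structures are reducts of $T$-convex valued fields with an enriched lift of the residue field. The main step is to show that they do not define the valuation.
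\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\A$ be the field of real algebraic numbers. Fix a tuple $f=(f_1,\ldots,f_m)$ of Nash functions on a neighborhood of $[0,1]$, defined over $\A$, and set
\[
F_i(x)=\int_0^x f_i(u)\,du,\qquad p=(F_1(1),\ldots,F_m(1))\in\R^m .
\]
The coordinates of $p$ are abelian integrals with algebraic data. Such integrals have a meaning in other ordered fields too. An expansion of an ordered field $K$ is \emph{definably complete} if every nonempty bounded definable subset of $K$ has a supremum. It is then real closed and satisfies the mean value theorem for definable functions \cite{Miller}. By a \emph{model for $f$} we mean a definably complete field with differentiable functions $G_i:[0,1]\to K$ such that $G_i'=f_i$ and $G_i(0)=0$. Its \emph{period vector} is $(G_1(1),\ldots,G_m(1))$. We are concerned with how much such a model, especially an o-minimal one, must resemble the real model.

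Van den Dries \cite{Dries96} asked whether a sentence that holds in all expansions of the real field also holds in all o-minimal expansions of real closed fields. Berarducci and Servi \cite{BS} showed that this would make the real exponential field decidable. Hrushovski and Peterzil \cite{HP} gave a negative answer, using the structure of Lipshitz and Robinson \cite{LR} to solve a functional equation whose formal solution diverges over $\C$. Their function has no real counterpart. So their example does not touch the case that matters for decidability, in which the functions are specified by differential equations that do have real solutions.

For a Pfaffian chain with rational coefficients and initial values, definable completeness and the differential equations form a recursive theory, all of whose models are o-minimal \cite{FS,Hieronymi}. The \emph{transfer principle} for the chain is the assertion that this theory is complete. For the exponential function it is known as the Transfer Conjecture, and it follows from Schanuel's conjecture \cite{BG}. To our knowledge, no chain has been known for which it fails.

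We shall see that it fails for the chain
\begin{equation}\label{chain}
g'=-2xg^2,\quad h'=-(6x+2x^3)h^3,\quad G_1'=2h,\quad G_2'=8x^2g^2h,\quad G_3'=g,
\end{equation}
with $g(0)=h(0)=1$ and $G_i(0)=0$. Over $\R$, the quantifier-free sentence
\begin{equation}\label{euler}
G_1(1)\,G_2(1)=G_3(1)
\end{equation}
is, after a rational substitution, Euler's identity
\[
\int_0^1\frac{du}{\sqrt{1-u^4}}\cdot\int_0^1\frac{u^2\,du}{\sqrt{1-u^4}}=\frac{\pi}{4}.
\]
There is an o-minimal field that satisfies \eqref{chain} but not \eqref{euler}; see Theorem~\ref{thm:transfer}.

This is an instance of an exact description. Let $\Lambda\subseteq\R^m$ be the smallest affine subspace that is defined over $\A$ and contains $p$. Our main result, Theorem~\ref{thm:main}, states that for every semialgebraic set $S\subseteq\R^m$ defined over $\A$,
\[
\begin{array}{c}\text{the period vector of every}\\ \text{o-minimal model for $f$ lies in $S$}\end{array}
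\quad\Longleftrightarrow\quad
\begin{array}{c}\text{$S$ contains a neighborhood}\\ \text{of $p$ in $\Lambda$.}\end{array}
\]
In other words, o-minimality yields the linear relations and the numerical approximations, and nothing else. No nonlinear relation between logarithms is known or expected, and the Transfer Conjecture itself is not decided here.

The implication from right to left is derived from W\"ustholz's analytic subgroup theorem. For the converse we construct models on the Hahn field $\R((t^\R))$, in the simplest case by setting
\[
G_i(x)=F_i(x)+t\,c_i(\st x).
\]
Here $\st$ is the standard part map, and the real functions $c_i$ may be as wild as we like, provided that they respect the functional equations of the $F_i$. The structure so obtained is a reduct of a $T$-convex valued field with an enriched lift of its residue field. Such valued fields are studied in \S~\ref{sec:pairs}, and the results there reduce o-minimality to the statement that the reduct does not define the valuation ring. To prove this statement we take two elementary extensions that have the same underlying field but different valuation rings, and show that their reducts are isomorphic. The isomorphism is built in \S~\ref{sec:der} out of derivations, whose existence is established by the method of Ax \cite{Ax}. A derivation obtained from a Schanuel property has also been used by Johnson \cite{Johnson}, in a different way, to construct a pathological weakly o-minimal field.

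\section{Definability in tame pairs}\label{sec:pairs}

\subsection{Preliminaries}
Throughout, ``definable'' allows parameters. Standard facts on semialgebraic sets and Nash functions may be found in \cite{BCR}.

\begin{nota}
Let $T$ be the theory of the real field with restricted analytic functions $\R_{\an}$, in a language $\LL$ that also has symbols for reciprocals and $n$th roots. By \cite{DMM}, $T$ is universally axiomatizable and eliminates quantifiers, so every substructure of a model is elementary. It is o-minimal and polynomially bounded, with field of exponents $\Q$, and its prime model is $\R$. The substructure generated by $A$ and $x$ is written $A\la x\ra$. The rank with respect to definable closure is written $\rk$.
\end{nota}

A convex subring $\OO$ of $K\models T$ is \emph{$T$-convex} if it is closed under all continuous functions $K\to K$ that are definable without parameters. The convex hull of a substructure is an example. We denote the maximal ideal by $\MM$, the valuation by $v$, and the residue field by $\res K$. The residue field is a model of $T$ in a natural way \cite{DL}. We need two facts about these valued fields.

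\begin{thm}[{\cite[Theorem~3.10]{DL}}]\label{qe}
The theory of the structures $(K,\OO)$, where $K\models T$ and $\OO$ is a proper $T$-convex subring, is complete and eliminates quantifiers.
\end{thm}

\begin{thm}[Wilkie inequality, {\cite[\S~5]{Dries97}}]\label{wilkie}
If $A\subseteq B$ is an extension of such structures and $\rk(B|A)$ is finite, then
\[
\rk(\res B|\res A)+\dim_\Q\bigl(v(B^\times)/v(A^\times)\bigr)\le\rk(B|A).
\]
\end{thm}

\begin{rem}[Hahn fields]\label{hahn}
Let $k\models T$. Order the Hahn field $k((t^\R))$ so that $t$ is positive and infinitesimal over $k$. It is real closed and spherically complete. Interpret each restricted analytic function on the unit cube by its Taylor series at the nearest point with coordinates in $k$. This gives a model of $T$. For $k=\R$ that is proved in \cite[\S~2]{DMM}, and the proof is the same in general: apart from the axioms for ordered fields with roots, the axioms of $T$ given there are identities involving sums, products, and substitutions of polynomials, and these pass from functions to their Taylor series. In particular,
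\begin{equation}\label{taylor}
F_i(a+z)=F_i(a)+\sum_{n\ge1}\frac{f_i^{(n-1)}(a)}{n!}\,z^n
\end{equation}
whenever $a\in k$, $0\le a\le1$, and the series $z$ has only positive exponents.
\end{rem}

\begin{ter}
Let $K_0=\R((t^\R))$, with valuation ring $\OO_0$ and maximal ideal $\MM_0$. A \emph{gap} of $K_0$ is a partition into a nonempty lower part with no maximum and a nonempty upper part with no minimum. A set \emph{straddles} the gap if it meets both parts. Each set of the form $a+t^\gamma\OO_0$ or $a+t^\gamma\MM_0$ determines two gaps, its upper and lower \emph{edges}.
\end{ter}

\begin{lem}\label{gaps}
Every gap of $K_0$ is such an edge. Hence some fractional linear map over $K_0$ carries it to the upper edge of $\OO_0$.
\end{lem}
\begin{proof}
Let $I$ be the set of $\gamma\in\R$ for which some coset $B_\gamma$ of $t^\gamma\OO_0$ straddles the gap. This coset is unique, $I$ is a nonempty initial segment of $\R$, and the $B_\gamma$ are nested. By spherical completeness they have a common point $a$. If $I=\R$, then $a$ is the maximum of the lower part or the minimum of the upper part. So $\beta=\sup I$ is finite.

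Suppose that $\beta\notin I$. Then $a+t^\beta\OO_0$ lies in one part, say the lower one. Every element above it is above some $B_\gamma$, and so belongs to the upper part. The gap is therefore the upper edge of $a+t^\beta\OO_0$.

Suppose that $\beta\in I$. The cosets of $t^\beta\MM_0$ in $B_\beta$ are ordered like $\R$. None of them straddles the gap, since any two of its points lie in one coset of $t^\gamma\OO_0$ for some $\gamma>\beta$. Thus one of them is the last in the lower part or the first in the upper part.
\end{proof}

\subsection{Extra structure on the small field}
The following are the tame pairs of \cite{DL}, except that the smaller model carries arbitrary additional functions.

\begin{defn}[Pairs]
A \emph{pair} is a structure $\KK=(K,k,\st,c)$ in which
\begin{itemize}
\item $K\models T$, and $k$ is a proper substructure, with convex hull $\OO$;
\item $\st:\OO\to k$ satisfies $x-\st x\in\MM$, and is extended by $0$ outside $\OO$;
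\item $c$ is a finite tuple of functions $k\to k$, represented by their graphs.
\end{itemize}
The ring $\OO$ is then proper and $T$-convex, and $\st$ identifies $\res K$ with $k$.

A \emph{good map} from $\KK$ to a pair $\KK'=(K',k',\st,c')$ is an $\LL$-isomorphism $\iota:A\to A'$ between substructures of $K$ and $K'$ such that
\begin{itemize}
\item $A\not\subseteq\OO$ and $\iota(A\cap\OO)=A'\cap\OO'$;
\item $A$ and $A'$ are closed under $\st$, and $\iota$ commutes with $\st$;
\item the restriction of $\iota$ to $A\cap k$ is a partial elementary map from $(k,c)$ to $(k',c')$.
\end{itemize}
\end{defn}

\begin{lem}\label{good}
Every good map is elementary.
\end{lem}
\begin{proof}
We may assume that both pairs are $\kappa$-saturated, where $\kappa>|A|+|\LL|$. Good maps preserve atomic formulas. By symmetry, it is enough to extend a good map $\iota:A\to A'$ with $|A|<\kappa$ to another such map whose domain contains a given $x\in K$. Write $k_A=A\cap k$.

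First suppose that $x\in k\smallsetminus A$. Choose $x'\in k'$ realizing the image of the type of $x$ over $k_A$ in $(k,c)$. For $a\in A\cap\OO$ we have $a<x$ if and only if $\st a<x$, and for $a\in A\smallsetminus\OO$ we have $a<x$ if and only if $a<0$. So $x$ and $x'$ realize corresponding cuts, and $\iota$ extends to an isomorphism $A\la x\ra\to A'\la x'\ra$. By Theorem~\ref{wilkie},
\[
\st(A\la x\ra)=k_A\la x\ra .
\]
Thus $A\la x\ra$ is closed under $\st$, and its valuation ring is the convex hull of $k_A\la x\ra$. The same holds on the other side, and it follows that the extension is good.

Now let $x$ be arbitrary. By the first case we can adjoin all elements of $\st(A\la x\ra)$ to $A$. After doing this $\omega$ times, we may assume that $\st(A\la x\ra)\subseteq A$. By Theorem~\ref{qe}, $\iota$ extends to an $\LL$-embedding of $A\la x\ra$ into $K'$ that respects the valuation rings. If $y\in A\la x\ra\cap\OO$, then $\iota(y)-\iota(\st y)\in\MM'$ and $\iota(\st y)\in k'$. Hence the extension commutes with $\st$. It adds no element of $k$, so it is good.
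\end{proof}

\begin{cor}\label{types}
Let $X\subseteq K_0$ be definable in a pair $\KK_0=(K_0,\R,\st,c)$. Then $X$ contains or avoids some interval $(b,\infty)$. It also contains or avoids some set $\{x:\OO_0<x<b\}$ with $b>\OO_0$.
\end{cor}
\begin{proof}
Each of these two families of sets is a partial type over $K_0$. By compactness it suffices to show that both types are complete. Let $x$ and $x'$ realize the same one of them in an elementary extension. They realize the same cut over $K_0$, so there is an $\LL$-isomorphism $K_0\la x\ra\to K_0\la x'\ra$ over $K_0$ that sends $x$ to $x'$. Neither $v(x)$ nor $v(x')$ belongs to $v(K_0^\times)$. By Theorem~\ref{wilkie}, both fields have residue field $\R$, and so their valuation rings are the convex hulls of $\R$. The isomorphism is therefore good, and Lemma~\ref{good} applies.
\end{proof}

\section{Functional equations and derivations}\label{sec:der}

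\subsection{Admissible functions}

\begin{defn}\label{adm}
A \emph{functional equation} consists of finitely many indices $i_l\in\{1,\ldots,m\}$, real numbers $\mu_l$, and continuous semialgebraic maps $x_l:[0,1]\to[0,1]$, such that the function
\[
V(u)=\sum_l\mu_lF_{i_l}(x_l(u))
\]
is semialgebraic. Arbitrary real parameters are allowed. A tuple $c=(c_1,\ldots,c_m)$ of functions $[0,1]\to\R$, extended by $0$ to $\R$, is \emph{admissible} if
\[
\sum_l\mu_lc_{i_l}(x_l(1))=\sum_l\mu_lc_{i_l}(x_l(0))
\]
for every functional equation. No regularity is required of the $c_i$.
\end{defn}

The addition theorems of Euler and Abel are functional equations in this sense. We do not need to classify them, because of the following specialization argument.

\begin{lem}\label{exist}
For every vector $y\in\R^m$ parallel to $\Lambda$, there is an admissible $c$ with $c_i(0)=0$ and $c_i(1)=y_i$ for all $i$.
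\end{lem}
\begin{proof}
Consider the real vector space that has as a basis the symbols $[i,x]$, where $1\le i\le m$ and $x\in[0,1]$. The elements
\begin{equation}\label{boundary}
\sum_l\mu_l\bigl([i_l,x_l(1)]-[i_l,x_l(0)]\bigr)
\end{equation}
that come from functional equations form a subspace. Admissible tuples are the same as linear forms that vanish on it. So it is enough to show that if \eqref{boundary} equals $\sum_i(\nu_i[i,1]+\nu_i'[i,0])$, then $\sum_i\nu_iy_i=0$.

Place the data $\mu_l$, $x_l$, $V$ in a semialgebraic family defined over $\Q$, with a parameter $z$ that has the $\mu_l$ among its coordinates. Let $Z$ be the set of parameters for which
\begin{itemize}
\item the $x_l:[0,1]\to[0,1]$ and $V:[0,1]\to\R$ are continuous functions;
\item $V'=\sum_l\mu_lf_{i_l}(x_l)x_l'$ at all but finitely many points;
\item the numbers $0$, $1$, $x_l(0)$, $x_l(1)$ have the same pattern of coincidences as in the given functional equation;
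\item all symbols other than the $[i,0]$ and $[i,1]$ cancel in \eqref{boundary}.
\end{itemize}
Then $Z$ is semialgebraic over $\A$ and contains the given parameter. The coefficient $\nu_i(z)$ of $[i,1]$ is a fixed integral linear form in the $\mu_l$. If $z\in Z$ has coordinates in $\A$, then integration gives
\[
\sum_i\nu_i(z)p_i=\sum_l\mu_l\bigl(F_{i_l}(x_l(1))-F_{i_l}(x_l(0))\bigr)=V(1)-V(0)\in\A .
\]
By the minimality of $\Lambda$, the linear form with coefficients $\nu_i(z)$ is then constant on $\Lambda$, and so $\sum_i\nu_i(z)y_i=0$. Such points $z$ are dense in $Z$. Hence the last equality holds on all of $Z$.
\end{proof}

\subsection{From derivations to automorphisms}

\begin{nota}
Let $k\models T$, and let $\Omega$ be the $k$-vector space of K\"ahler differentials of the field $k$ over $\R$. For $a\in k$ with $0\le a\le1$, set
\[
\omega_i(a)=d(F_i(a))-f_i(a)\,da\in\Omega .
\]
A family of elements $e_i(a)$ of $k$ or $k[[t]]$, indexed by the same $i$ and $a$, is \emph{compatible} if, for all \emph{real} coefficients $\mu_l$,
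\[
\sum_l\mu_l\omega_{i_l}(a_l)=0\quad\Longrightarrow\quad\sum_l\mu_le_{i_l}(a_l)=0 .
\]
\end{nota}

If $q$ is a real Nash function and $b$ is a tuple from $k$ that lies in its domain and is algebraically independent over $\R$, then
\begin{equation}\label{nash}
d(q(b))=\sum_s\frac{\partial q}{\partial z_s}(b)\,db_s ,
\end{equation}
as one sees by differentiating the minimal polynomial of $q$. The next lemma is the Lie derivative argument of \cite{Ax}.

\begin{lem}\label{deriv}
For every compatible family $e_i(a)\in k$ there is a derivation $D$ of $k$ over $\R$ such that $D(F_i(a))-f_i(a)Da=e_i(a)$ for all $i$ and $a$.
\end{lem}
\begin{proof}
Choose a basis of $k$ over $\R$ with respect to definable closure. Each element of $k$ is the value of an $\R_{\an}$-definable function at a tuple of distinct basis elements. This function is $C^1$ near the tuple, and its germ there is determined by the value. Partial differentiation thus defines one derivation $\partial$ of $k$ for each basis element. These derivations satisfy $\partial(F_i(a))=f_i(a)\partial a$, and their common field of constants is $\R$.

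Let $L_\partial$ be the Lie derivative on $\Omega$, given by $L_\partial(x\,dy)=\partial x\,dy+x\,d(\partial y)$. Then
\[
L_\partial\omega_i(a)=\partial a\cdot\bigl(d(f_i(a))-f_i'(a)\,da\bigr)=0 .
\]
Here we use \eqref{nash} if $a\notin\R$, and $\partial a=0$ otherwise.

Let $W$ be the real span of all the $\omega_i(a)$. We claim that a real basis of $W$ is linearly independent over $k$. Otherwise, take a shortest relation and normalize one coefficient to be $1$. Applying $L_\partial$ gives a shorter relation, so every $\partial$ annihilates every coefficient. The coefficients are then real, a contradiction.

By compatibility, $\omega_i(a)\mapsto e_i(a)$ defines an $\R$-linear map $W\to k$. By the claim, it extends to a $k$-linear map $\Omega\to k$. The corresponding derivation is as required.
\end{proof}

\begin{lem}\label{compat}
Let $c$ be admissible, let $(k,c^*)$ be an elementary extension of $(\R_{\an},c)$, and write $a^\circ\in\R$ for the real standard part of $a$. Then the family $c_i^*(a)-c_i(a^\circ)$ is compatible.
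\end{lem}
\begin{proof}
Suppose that $\sum_{l=1}^n\mu_l\omega_{i_l}(a_l)=0$, with real $\mu_l$. Put $a=(a_l)_l$ and $w=\sum_l\mu_lF_{i_l}(a_l)$. Then
\begin{equation}\label{dw}
dw=\sum_l\mu_lf_{i_l}(a_l)\,da_l .
\end{equation}
Since the characteristic is $0$, it follows that $w$ is algebraic over $\R(a)$.

Let $b$ be a transcendence basis of $\R(a)$ over $\R$. If $b$ is empty, then $a$ is real and there is nothing to prove. Otherwise there are an open semialgebraic cell $B$ and Nash maps $\xi:B\to[0,1]^n$ and $U:B\to\R$, all over $\R$, such that $b\in B(k)$, $a=\xi(b)$, and $w=U(b)$. The partial derivatives of the real function
\[
U-\sum_l\mu_lF_{i_l}\circ\xi_l
\]
are Nash functions on $B$. They vanish at $b$, by \eqref{nash}, \eqref{dw}, and the linear independence of the $db_s$. As $b$ is algebraically independent over $\R$, they vanish identically. Hence $\sum_l\mu_lF_{i_l}(x_l)$ is a semialgebraic function of $x$ on the connected semialgebraic set $C=\xi(B)$.

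The point $a^\circ$ lies in the closure of $C$. By curve selection, each $x\in C$ is joined to $a^\circ$ by a continuous semialgebraic path in $C\cup\{a^\circ\}$. This path gives a functional equation. Therefore
\[
\sum_l\mu_lc_{i_l}(x_l)=\sum_l\mu_lc_{i_l}(a_l^\circ)\qquad\text{for all }x\in C .
\]
This is a first-order statement about $(\R_{\an},c)$. It remains true in $(k,c^*)$, where we may take $x=a$.
\end{proof}

\begin{prop}\label{auto}
Let $E_i(a)\in tk[[t]]$ be a compatible family. There is an automorphism $\sigma$ of the ordered field $K=k((t^\R))$ that fixes $K_0$ pointwise, preserves leading terms, and satisfies
\[
\sigma(F_i(x))=F_i(\sigma x)+E_i(a)
\]
for all $i$ and all $x\in K$ with $0\le x\le1$, where $a\in k$ is the constant term of $x$.
\end{prop}
\begin{proof}
By a \emph{lift} we mean an $\R$-algebra homomorphism $\rho:k\to k[[t]]$ that is the identity modulo $t$. A lift embeds one real closed field into another, namely $k$ into $K$, so it commutes with all semialgebraic functions over $\R$. Its \emph{defect} is the family
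\[
\delta^\rho_i(a)=\rho(F_i(a))-F_i(\rho a)\in tk[[t]] .
\]
Every defect is compatible. Indeed, the derivation $\frac{d}{dt}\circ\rho$ induces an $\R$-linear map $\Omega\to k[[t]]$ that sends $x\,dy$ to $\rho(x)\frac{d}{dt}\rho(y)$. Since $\rho(f_i(a))=f_i(\rho a)$, this map sends $\omega_i(a)$ to $\frac{d}{dt}\delta_i^\rho(a)$, and a series in $tk[[t]]$ is determined by its derivative.

We construct lifts $\rho_n$ with $\delta^{\rho_n}\equiv E \pmod{t^n}$, starting from the inclusion $\rho_1$. Given $\rho_n$, the coefficients of $t^n$ in $E-\delta^{\rho_n}$ form a compatible family $e$. Let $D$ be the derivation given by Lemma~\ref{deriv}, acting coefficientwise on $k[[t]]$, and set
\[
\rho_{n+1}=\exp(t^nD)\circ\rho_n .
\]
This is a lift, and $\rho_{n+1}\equiv\rho_n+t^nD\pmod{t^{n+1}}$. By \eqref{taylor}, modulo $t^{n+1}$,
\[
\delta_i^{\rho_{n+1}}(a)\equiv\delta_i^{\rho_n}(a)+t^n\bigl(D(F_i(a))-f_i(a)Da\bigr)\equiv E_i(a).
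\]
The $\rho_n$ converge $t$-adically to a lift $\rho$ whose defect is $E$.

Define $\sigma(\sum_\gamma a_\gamma t^\gamma)=\sum_\gamma\rho(a_\gamma)t^\gamma$. If $I\subseteq\R$ is well ordered, then so is $I+\mathbb N$, and each of its elements has finitely many representations as such a sum. Hence $\sigma$ is a well-defined field embedding that commutes with infinite sums. It fixes $K_0$ and preserves leading terms, so it preserves the order. Its image is spherically complete and has $K$ as an immediate extension. Thus $\sigma$ is surjective.

Finally, write $x=a+z$ and apply $\sigma$ to \eqref{taylor}:
\[
\sigma(F_i(x))=E_i(a)+F_i(\rho a)+\sum_{n\ge1}\frac{f_i^{(n-1)}(\rho a)}{n!}(\sigma z)^n=E_i(a)+F_i(\rho a+\sigma z).
\]
The last equality is a rearrangement of the Taylor series of $F_i$ at $a$.
\end{proof}

\section{Transfer}

\subsection{Twisted primitives}
Fix admissible tuples $c_r=(c_{r1},\ldots,c_{rm})$ and series $\varepsilon_r\in t\R[[t]]$, for $r=1,\ldots,d$. Let $c$ list all the functions $c_{ri}$, and let $\KK_0=(K_0,\R,\st,c)$.

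\begin{defn}
Let $\KK=(K,k,\st,c^*)$ be an elementary extension of $\KK_0$. Its \emph{twisted reduct} $\widetilde\KK$ is the ordered field $K$, expanded only by the functions
\begin{equation}\label{twist}
G_i(x)=F_i(x)+\sum_r\varepsilon_rc^*_{ri}(\st x),\qquad 0\le x\le1,
\end{equation}
which are set equal to $0$ outside $[0,1]$.
\end{defn}

The map $\st$ is locally constant, so $G_i'=f_i$ on $[0,1]$.

\begin{prop}\label{undefinable}
The ring $\OO_0$ is not definable in $\widetilde\KK_0$.
\end{prop}
\begin{proof}
Let $(k,c^*)$ be a proper elementary extension of $(\R_{\an},c)$, and let $K=k((t^\R))$. There are two pairs on $K$,
\[
\KK_1=(K,\R,\st_1,c)\qquad\text{and}\qquad\KK_2=(K,k,\st_2,c^*),
\]
where $\st_1$ takes the real standard part and $\st_2$ the constant term. Their valuation rings $\OO_1$ and $\OO_2$ are the convex hulls of $\R$ and $k$, so $\OO_1\ne\OO_2$. The inclusion of $K_0$ is a good map from $\KK_0$ to each of them. By Lemma~\ref{good}, both are elementary extensions of $\KK_0$.

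By Lemma~\ref{compat}, the family
\[
E_i(a)=\sum_r\varepsilon_r\bigl(c_{ri}^*(a)-c_{ri}(a^\circ)\bigr)
\]
is compatible. Let $\sigma$ be given by Proposition~\ref{auto}. Let $0\le x\le1$ and $a=\st_2x$. Then $\st_1x=a^\circ$ and $\st_2\sigma x=a$. Since $\sigma$ fixes $K_0$,
\[
\sigma\Bigl(F_i(x)+\sum_r\varepsilon_rc_{ri}(\st_1x)\Bigr)=F_i(\sigma x)+\sum_r\varepsilon_rc^*_{ri}(\st_2\sigma x).
\]
Thus $\sigma$ is an isomorphism $\widetilde\KK_1\to\widetilde\KK_2$ over $K_0$.

A formula with parameters in $K_0$ that defines $\OO_0$ in $\widetilde\KK_0$ would define $\OO_1$ in $\widetilde\KK_1$ and $\OO_2$ in $\widetilde\KK_2$. We would then have $\sigma(\OO_1)=\OO_2$. But $\sigma$ preserves the order and fixes $\R$, so $\sigma(\OO_1)=\OO_1$.
\end{proof}

\begin{thm}\label{omin}
The structure $\widetilde\KK_0$ is o-minimal.
\end{thm}
\begin{proof}
By Lemma~\ref{gaps} and Proposition~\ref{undefinable}, no gap is definable in $\widetilde\KK_0$. So this structure is definably complete.

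Let $X\subseteq K_0$ be definable in it. We claim that $X$ contains or avoids an interval that straddles the upper edge of $\OO_0$. By Corollary~\ref{types}, after passing to the complement if necessary, $X$ contains $\{x:\OO_0<x<b\}$ for some $b>\OO_0$. By definable completeness,
\[
a_0=\inf\{a\in[0,b):(a,b)\subseteq X\}
\]
exists in $K_0$. There is no least element above $\OO_0$, so $a_0\in\OO_0$. The interval $(a_0,b)$ proves the claim.

Now apply the claim, and the first part of Corollary~\ref{types}, to the images of $X$ under fractional linear maps. In view of Lemma~\ref{gaps}, we find that $X$ contains or avoids an interval straddling any given gap, an interval on either side of any given point, and an interval at either end of $K_0$. Thus every complete $1$-type over $K_0$ in the language of order contains a point or an interval that $X$ contains or avoids. By compactness, finitely many of these cover $K_0$. Hence $X$ is a finite union of points and intervals.
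\end{proof}

\begin{cor}\label{realize}
Every point of $\Lambda(K_0)$ that has coordinates in $\R[[t]]$ and constant term $p$ is the period vector of an o-minimal model for $f$ on $K_0$.
\end{cor}
\begin{proof}
Write the point as $p+\sum_r\varepsilon_ry_r$, where the $y_r\in\R^m$ are parallel to $\Lambda$ and $\varepsilon_r\in t\R[[t]]$. Choose $c_r$ for $y_r$ by Lemma~\ref{exist}. Then the functions \eqref{twist} vanish at $0$ and have the prescribed values at $1$. Now use Theorem~\ref{omin}.
\end{proof}

\subsection{Persistence of linear relations}
We use the analytic subgroup theorem in the following form.

\begin{thm}[{\cite{Wustholz}, \cite[Chapter~6]{HW}}]\label{ast}
Let $J$ be a connected commutative algebraic group over $\overline\Q$, and let $u\in\Lie J(\C)$ satisfy $\exp u\in J(\overline\Q)$. Then the smallest $\overline\Q$-subspace of $\Lie J$ whose complex span contains $u$ is the Lie algebra of a connected algebraic subgroup of $J$.
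\end{thm}

\begin{prop}\label{linear}
The period vector of any model $(K,G_1,\ldots,G_m)$ for $f$ lies in $\Lambda(K)$.
\end{prop}
\begin{proof}
After adjoining the constant function $1$ to $f$, it is enough to show that $\sum_i\nu_ip_i=0$, with $\nu_i\in\A$, implies $\sum_i\nu_iG_i(1)=0$.

Let $C_i$ be the smooth projective curve over $\A$ with function field $\A(x,f_i)$. The branch $f_i$ determines a Nash arc $\gamma_i:[0,1]\to C_i(\R)$, along which the form $f_i\,dx$ is regular. Let $J_i$ be the generalized Jacobian of $C_i$ whose modulus $\mathfrak m_i$ is the polar divisor of this form. Let $\varphi_i$ be the canonical map into $J_i$, normalized by $\varphi_i(\gamma_i(0))=0$. Both are defined over $\A$, and $\varphi_i^*$ identifies the invariant forms on $J_i$ with the forms on $C_i$ whose poles are bounded by $\mathfrak m_i$; see \cite[Chapter~V]{Serre}. Let $\eta_i$ be the invariant form that corresponds to $f_i\,dx$, and set
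\[
J=\prod_iJ_i,\qquad\eta=\sum_i\nu_i\eta_i,\qquad\alpha=(\varphi_i\circ\gamma_i)_i:[0,1]\to J(\R).
\]

Lift $\alpha$ through the exponential map to a path from $0$ to some $u\in\Lie J(\R)$. Then $\exp u=\alpha(1)\in J(\A)$ and $\eta(u)=\sum_i\nu_ip_i=0$. The subgroup $H$ given by Theorem~\ref{ast} therefore satisfies $\eta|_H=0$. It is defined over $\A$, because $u$ is real. With endpoints fixed, $\alpha$ is homotopic to the path $s\mapsto\exp(su)$, which lies in $H(\R)$. By the comparison theorems for semialgebraic homotopy \cite[Chapter~III]{DK}, there is a semialgebraic homotopy over $\A$, with fixed endpoints, from $\alpha$ to a path $\beta$ in $H(\R)$.

We next integrate $\eta$ inside $K$. In the rest of the proof, paths and open sets are semialgebraic over $\A$, so that they may be interpreted in $K$. Let $W\subseteq J(\R)$ be open. A definable function $P:W(K)\to K$ is a \emph{local primitive} if, for every path $\xi$ in $W$, the function $P\circ\xi$ is continuous and has derivative $\eta(\xi')$ outside a finite set.

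Let $g_i=\dim J_i$, and consider the Nash map
\[
\Psi:\prod_i(0,1)^{g_i}\to J(\R),\qquad(x_{il})\mapsto\Bigl(\sum_l\varphi_i(\gamma_i(x_{il}))\Bigr)_i .
\]
A basis of the invariant forms on $J_i$ pulls back to $g_i$ linearly independent analytic forms on $(0,1)$. Hence the Jacobian determinant of $\Psi$ is nonzero at some rational point, and $\Psi$ has a Nash inverse over $\A$ on a nonempty open set $W$. We have $\Psi^*\eta=\sum_{i,l}\nu_if_i(x_{il})\,dx_{il}$. So composing this inverse with $\sum_{i,l}\nu_iG_i(x_{il})$ gives a local primitive on $W$. Since $\eta$ is invariant, there is also one on each translate of $W$ by a point of $J(\A)$. These translates cover $J(\R)$.

Given a path $\xi$, cut it at rational times into pieces, each of which lies in the domain of a local primitive. Let $I(\xi)\in K$ be the sum of the increments of these primitives. By the mean value theorem in $K$, this sum does not depend on the choices, and
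\[
I(\alpha)=\sum_i\nu_iG_i(1),\qquad I(\beta)=0 .
\]
Subdivide the homotopy from $\alpha$ to $\beta$ into rational squares, each of which is mapped into the domain of a local primitive. The boundary of each square contributes $0$. Summing over the squares gives $I(\alpha)=I(\beta)$.
\end{proof}

\subsection{The main theorems}

\begin{thm}\label{thm:main}
For a semialgebraic set $S\subseteq\R^m$ defined over $\A$, the following are equivalent:
\begin{enumerate}
\item the period vector of every model $K$ for $f$ lies in $S(K)$;
\item the period vector of every o-minimal model $K$ for $f$ lies in $S(K)$;
\item $S$ contains a neighborhood of $p$ in $\Lambda$.
\end{enumerate}
In particular, a polynomial over $\A$ vanishes at the period vector of every o-minimal model for $f$ if and only if it belongs to the ideal generated by the polynomials over $\A$ of degree $1$ that vanish at $p$.
\end{thm}
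\begin{proof}
Clearly (1) implies (2).

Suppose that (3) fails. By Nash curve selection, there is an analytic arc $y(\tau)$, possibly constant, with $y(0)=p$ and $y(\tau)\in\Lambda\smallsetminus S$ for all small $\tau>0$. Its Taylor series $y(t)$ is a point of $\Lambda(K_0)\smallsetminus S(K_0)$. By Corollary~\ref{realize}, (2) fails.

Suppose that (3) holds. Choose an open box $B$ with rational vertices such that $p\in B\cap\Lambda\subseteq S$. Let $M$ be a rational bound for all the $|f_i'|$ on $[0,1]$. In any model $K$ for $f$, including the real one, the mean value theorem gives
\[
\Bigl|G_i(1)-\frac1N\sum_{j=1}^Nf_i(j/N)\Bigr|\le\frac MN
\]
for every positive integer $N$. Hence the period vector lies in $B(K)$. It lies in $\Lambda(K)$ by Proposition~\ref{linear}, and (1) follows.

For the last assertion, note that a polynomial that vanishes on a neighborhood of $p$ in $\Lambda$ vanishes on $\Lambda$, and that the ideal of $\Lambda$ is generated by its elements of degree $1$.
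\end{proof}

\begin{cor}
If all o-minimal models for $f$ are elementarily equivalent in the language of ordered rings with $G_1,\ldots,G_m$, then the transcendence degree of $\Q(p)$ equals $\dim\Lambda$.
\end{cor}
\begin{proof}
The real model is o-minimal. So every polynomial over $\A$ that vanishes at $p$ vanishes at the period vector of every o-minimal model, and hence on $\Lambda$.
\end{proof}

\begin{thm}\label{thm:transfer}
There is an o-minimal expansion of a real closed field by everywhere defined $C^\infty$ functions $g,h,G_1,G_2,G_3$ that satisfy the equations \eqref{chain}, with their initial conditions, and for which
\[
G_1(1)\,G_2(1)\ne G_3(1).
\]
It is not elementarily equivalent to the real field with the same Pfaffian chain. Thus the transfer principle for this chain is false.
\end{thm}
\begin{proof}
Let $g=(1+x^2)^{-1}$ and $h=(1+6x^2+x^4)^{-1/2}$, which solve the first two equations, and let $f=(2h,\,8x^2g^2h,\,g)$. The substitution $u=2x/(1+x^2)$ gives
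\[
p_1=\int_0^1\frac{du}{\sqrt{1-u^4}}=\tfrac14\mathrm B\bigl(\tfrac14,\tfrac12\bigr),\qquad
p_2=\int_0^1\frac{u^2\,du}{\sqrt{1-u^4}}=\tfrac14\mathrm B\bigl(\tfrac34,\tfrac12\bigr),
\]
where $\mathrm B$ is the beta function. Hence $p_1p_2=\pi/4=p_3$, and \eqref{euler} holds over $\R$.

Suppose that $X_1X_2-X_3$ vanishes on $\Lambda$. A product of two affine functions is affine only if one of them is constant, so $X_1$ or $X_2$ is constant on $\Lambda$. As $\Lambda$ is defined over $\A$, it follows that $p_1$ or $p_2$ is algebraic. This contradicts Schneider's theorem \cite{Schneider} that $\mathrm B(a,b)$ is transcendental whenever $a$, $b$, and $a+b$ are rational and not integers. By Theorem~\ref{thm:main}, \eqref{euler} therefore fails in some o-minimal model for $f$.

It remains to extend the $G_i$ beyond $[0,1]$. Each $f_i$ is even and satisfies $f_i(1/x)=x^2f_i(x)$. Set $G_i(x)=2G_i(1)-G_i(1/x)$ for $x>1$, and $G_i(x)=-G_i(-x)$ for $x<0$. These extensions are definable, and they satisfy $G_i'=f_i$ everywhere.
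\end{proof}

\begin{thebibliography}{99}

\bibitem{Ax} J. Ax, \emph{On Schanuel's conjectures}, Ann. of Math. (2) \textbf{93} (1971), 252--268.

\bibitem{BG} A. Berarducci and F. Gallinaro, \emph{On the elementary theory of the real exponential field}, preprint, 2026.

\bibitem{BS} A. Berarducci and T. Servi, \emph{An effective version of Wilkie's theorem of the complement and some effective o-minimality results}, Ann. Pure Appl. Logic \textbf{125} (2004), 43--74.

\bibitem{BCR} J. Bochnak, M. Coste, and M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem{DK} H. Delfs and M. Knebusch, \emph{Locally semialgebraic spaces}, Lecture Notes in Math., vol. 1173, Springer, 1985.

\bibitem{Dries96} L. van den Dries, \emph{O-minimal structures}, Logic: from foundations to applications, Oxford Univ. Press, 1996, 137--185.

\bibitem{Dries97} L. van den Dries, \emph{$T$-convexity and tame extensions II}, J. Symbolic Logic \textbf{62} (1997), 14--34.

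\bibitem{DL} L. van den Dries and A. H. Lewenberg, \emph{$T$-convexity and tame extensions}, J. Symbolic Logic \textbf{60} (1995), 74--102.

\bibitem{DMM} L. van den Dries, A. Macintyre, and D. Marker, \emph{The elementary theory of restricted analytic fields with exponentiation}, Ann. of Math. (2) \textbf{140} (1994), 183--205.

\bibitem{FS} A. Fornasiero and T. Servi, \emph{Definably complete Baire structures and Pfaffian closure}, Fund. Math. \textbf{209} (2010), 215--241.

\bibitem{Hieronymi} P. Hieronymi, \emph{An analogue of the Baire category theorem}, J. Symbolic Logic \textbf{78} (2013), 207--213.

\bibitem{HP} E. Hrushovski and Y. Peterzil, \emph{A question of van den Dries and a theorem of Lipshitz and Robinson; not everything is standard}, J. Symbolic Logic \textbf{72} (2007), 119--122.

\bibitem{HW} A. Huber and G. W\"ustholz, \emph{Transcendence and linear relations of $1$-periods}, Cambridge Tracts in Math., vol. 227, Cambridge Univ. Press, 2022.

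\bibitem{Johnson} W. Johnson, \emph{Weakly o-minimal fields have the exchange property but not generic differentiability}, arXiv:2606.08527, 2026.

\bibitem{LR} L. Lipshitz and Z. Robinson, \emph{Overconvergent real closed quantifier elimination}, Bull. London Math. Soc. \textbf{38} (2006), 897--906.

\bibitem{Miller} C. Miller, \emph{Expansions of dense linear orders with the intermediate value property}, J. Symbolic Logic \textbf{66} (2001), 1783--1790.

\bibitem{Schneider} T. Schneider, \emph{Zur Theorie der Abelschen Funktionen und Integrale}, J. Reine Angew. Math. \textbf{183} (1941), 110--128.

\bibitem{Serre} J.-P. Serre, \emph{Algebraic groups and class fields}, Graduate Texts in Math., vol. 117, Springer, 1988.

\bibitem{Wustholz} G. W\"ustholz, \emph{Algebraische Punkte auf analytischen Untergruppen algebraischer Gruppen}, Ann. of Math. (2) \textbf{129} (1989), 501--517.

\end{thebibliography}

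\end{document}
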